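\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{THM}{Theorem}
\renewcommand{\theTHM}{\Alph{THM}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\adeg}{\widehat{\deg}\,}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\geo}{\mathrm{geo}}

\title{Divisors splitting completely in infinite towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14G40, 14F35, 14G17, 11G30}

\keywords{\'Etale fundamental group, decomposition groups, arithmetic surfaces, rational curves}

\begin{document}

\begin{abstract}
Ihara asked whether infinitely many primes can split completely in an infinite unramified extension of a global field. We answer the same question for prime divisors on regular projective schemes of dimension at least two, over the integers or over an algebraically closed field: this happens only for extensions which come from dimension one. As an application, we show in every characteristic that a non-uniruled surface with infinite \'etale fundamental group contains only finitely many rational curves.
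\end{abstract}

\maketitle

\section{Introduction}
This paper is about the decomposition of prime divisors in infinite Galois coverings. Let $X$ be a regular integral scheme with function field $K$. A \emph{tower} over $X$ is an infinite Galois extension $L/K$, and we write $G$ for its group. The tower is \emph{unramified} over an open set $V\subset X$ if $G$ is a quotient of the \'etale fundamental group $\pi_1(V)$. When $\dim X=2$, the tower is \emph{tame} if it is unramified outside a strict normal crossing divisor and tamely ramified at the generic points of that divisor.

Each prime divisor $D\subset X$ has a decomposition group $G_D\subset G$, defined up to conjugation, and $D$ \emph{splits completely} when $G_D$ is trivial. We will study the series
\[
 \sigma(X,L)=\sum_{D}\frac1{|G_D|},
\]
taken over all prime divisors of $X$, with $1/\infty=0$. If it converges then only finitely many prime divisors split completely.

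\subsection{The main result}
Ihara \cite{Ihara} showed that the primes which split completely in an infinite unramified extension of a global field are sparse, and asked whether there can be infinitely many of them. For number fields, Hajir, Maire and Ramakrishna \cite{HMR} gave a positive answer, by cutting Golod--Shafarevich towers with at most tame ramification. Infinite unramified towers of a geometric nature have recently been found over arithmetic surfaces by Chenal \cite{Chenal} and by Keller and Pagano \cite{KP}, also by the Golod--Shafarevich method. We prove that for all such towers the answer to Ihara's question is negative.

\begin{THM}\label{THM:arith}
Let $X$ be a regular integral scheme of dimension at least two, flat and projective over $\bb Z$. Let $L/K$ be a tower which is unramified over $X$, or merely tame if $\dim X=2$. Then $\sigma(X,L)<\infty$, or $L$ is a finite extension of $K\cdot k_L$, where $k_L$ is the field of algebraic numbers contained in $L$.
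\end{THM}

For an arithmetic surface this is a finiteness statement about all the algebraic points of a curve at once, with no bound on their degrees or heights. The proof does not use the Mordell conjecture.

\subsection{A version over algebraically closed fields}
Over an algebraically closed field the exceptional towers are those pulled back from a curve.

\begin{THM}\label{THM:geom}
Let $X$ be a smooth projective variety of dimension at least two over an algebraically closed field $k$ of any characteristic. Let $L/K$ be a tower which is unramified over $X$, or merely tame if $\dim X=2$. Then $\sigma(X,L)<\infty$, or $L=K'\cdot M$, where $K'$ is a finite extension of $K$ and $M$ has transcendence degree one over $k$.
\end{THM}

Neither theorem makes any assumption on the group $G$. If its finite subgroups have bounded order, as for a compact $\ell$-adic Lie group, then $\sigma(X,L)<\infty$ means that only finitely many prime divisors have finite decomposition group.

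\subsection{Rational curves on surfaces}
Lang's conjecture that a complex surface of general type contains finitely many rational curves is now a theorem; see \cite[Theorem 1.1]{GHX}, where it is derived from work of OpenAI. In positive characteristic the statement is false, even for surfaces which are not uniruled (\S\ref{SS:examples}). It becomes true when the fundamental group is infinite.

\begin{THM}\label{THM:rational}
Let $X$ be a smooth projective surface over an algebraically closed field of any characteristic. If $\pi_1(X)$ is infinite and $X$ is not uniruled, then $X$ contains only finitely many rational curves.
\end{THM}

The three theorems rest on one inequality, proved in Section \ref{S:combs}. Its hypotheses are verified over a field in Section \ref{S:field} and for arithmetic surfaces in Section \ref{S:arith}. The proofs are completed in Section \ref{S:proofs}. Earlier work is discussed in \S\ref{SS:comparison}.

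\section{Towers and combs}\label{S:combs}

\subsection{Levels}
Fix a tower which is unramified over a dense open set $V\subset X$. A \emph{level} is the connected \'etale covering $\pi:Y\to V$ attached to a finite continuous quotient $\Gamma$ of $G$. We count $V$ itself as a level.

Let $D$ be a prime divisor of $X$ contained in $V$. The divisor $\pi^*D$ is reduced, and $\Gamma$ permutes its components transitively. We write $E|D$ when $E$ is one of them, and $n_D$ for the order of the image of $G_D$ in $\Gamma$. Then
\[
 n_D\le |G_D|,\qquad \pi_*E=n_DD,\qquad \pi^*\pi_*E=\sum_{\gamma\in\Gamma}\gamma E .
\]

\subsection{The comb inequality}
Let $\cD$ be a set of prime divisors of $X$, all contained in $V$ and with finite decomposition groups. For a level $Y$, let $\mathrm{Div}_{\cD}(Y)$ be the real vector space freely generated by the prime divisors lying above members of $\cD$.

\begin{proposition}\label{P:comb}
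Fix $A\in\cD$, a constant $c>0$ and a function $s:\cD\to\bb R_{>0}$. Suppose that for every level the space $\mathrm{Div}_{\cD}(Y)$ carries a symmetric bilinear form with the following properties.
\begin{enumerate}
\item\label{I:proj} The form is $\Gamma$-invariant, and $\pi^*D\cdot Z=D\cdot\pi_*Z$ for all $D\in\cD$ and all $Z$.
\item\label{I:pos} Distinct prime divisors have non-negative product.
\item\label{I:hodge} $(Z-\gamma Z)^2\le0$ for all $Z$ and all $\gamma\in\Gamma$.
\item\label{I:adj} $E^2\ge-n_Ds(D)$ whenever $E|D$.
\item\label{I:count} If $\tilde A|A$ and $D\ne A$, then at most $c\,n_A\,(A\cdot D)$ divisors $E|D$ satisfy $\tilde A\cdot E\neq0$.
\end{enumerate}
Then
\[
 \sum_{D\in\cD,\ D\ne A}\frac{A\cdot D}{s(D)\,|G_D|}\le c\,s(A).
\]
\end{proposition}

\begin{proof}
Fix a finite set $\mathcal S\subset\cD-\{A\}$, a level $Y$, and $\tilde A|A$. For $D\in\mathcal S$, item (\ref{I:proj}) gives
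\begin{equation}\label{E:sum}
 \sum_{E|D}\tilde A\cdot E=n_A\,(A\cdot D).
\end{equation}
By item (\ref{I:count}) and the Cauchy--Schwarz inequality,
\begin{equation}\label{E:squares}
 \sum_{E|D}(\tilde A\cdot E)^2\ge\frac{n_A}{c}\,(A\cdot D).
\end{equation}
Consider the following comb, with handle $\tilde A$ and weighted teeth:
\[
 Z=\tilde A+\sum_{D\in\mathcal S}\sum_{E|D}t_EE,\qquad t_E=\frac{\tilde A\cdot E}{n_Ds(D)}\ge0 .
\]
Expand $Z^2$ and discard the products of distinct teeth, which are non-negative. By item (\ref{I:adj}), each tooth contributes
\[
 2t_E\,\tilde A\cdot E+t_E^2E^2\ge\frac{(\tilde A\cdot E)^2}{n_Ds(D)} .
\]
Together with \eqref{E:squares}, this gives
\begin{equation}\label{E:lower}
 Z^2\ge n_A\left(-s(A)+\frac1c\sum_{D\in\mathcal S}\frac{A\cdot D}{s(D)\,|G_D|}\right).
\end{equation}

On the other hand, items (\ref{I:proj}) and (\ref{I:hodge}) imply $Z^2\le Z\cdot\gamma Z$ for every $\gamma$. Summing over $\Gamma$, we get
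\begin{equation}\label{E:upper}
 |\Gamma|\,Z^2\le Z\cdot\pi^*\pi_*Z=(\pi_*Z)^2 .
\end{equation}
By \eqref{E:sum} we have $\pi_*Z=n_AZ_0$, where
\[
 Z_0=A+\sum_{D\in\mathcal S}\frac{A\cdot D}{s(D)}\,D
\]
does not depend on the level. The expression in parentheses in \eqref{E:lower} is therefore at most $n_AZ_0^2/|\Gamma|$. Since $n_A\le|G_A|$ and $|\Gamma|$ is unbounded, that expression is non-positive. As $\mathcal S$ was arbitrary, the proposition follows.
\end{proof}

\subsection{Examples}\label{SS:examples}
The exceptions in Theorems \ref{THM:arith} and \ref{THM:geom} are necessary. The towers of \cite{HMR} can be pulled back to the projective line over a ring of integers. An infinite unramified tower over a curve $B$ can be pulled back to $B\times B'$. In both cases infinitely many fibers split completely.

By \cite[Theorem 1.1]{Chenal}, there is a regular projective arithmetic surface with an unramified tower whose group is an infinite pro-$2$ group. A closed point of the generic fiber splits completely in this tower as soon as its residue field has odd narrow class number. By Proposition \ref{P:arith} below, the generic fiber has only finitely many such points, in all degrees together.

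The hypothesis on $\pi_1(X)$ in Theorem \ref{THM:rational} cannot be dropped; compare with \cite{BT}. Let $C$ be an ordinary hyperelliptic curve of genus at least two over $\bb F_q$, with $q$ odd. Let $X$ be the minimal resolution of the quotient of $C\times C$ by the diagonal hyperelliptic involution. It is a surface of general type, and the graphs of the powers of Frobenius map to infinitely many rational curves on it. The second cohomology of a uniruled surface is spanned by algebraic classes. Here it contains $H^1(C)^{\otimes2}$, on which Frobenius has an eigenvalue that is a $p$-adic unit. So $X$ is not uniruled.

\subsection{Comparison}\label{SS:comparison}
Over $\bb C$, the Shafarevich maps of Campana \cite{Campana} and Koll\'ar \cite{Kollar} show that divisors with finite decomposition group are countable in number, unless they come from a map to a curve. For towers defined by reductive complex representations, finiteness follows from the Shafarevich morphism of Eyssidieux \cite{Eyssidieux}. For curves over number fields, towers with a split point were studied by Frey, Kani and V\"olklein \cite{FKV}. Points of \emph{bounded} degree can be controlled by Faltings' theorem when the gonality grows in the tower; see \cite{Frey} and \cite{CT}. I do not know of an earlier finiteness theorem for arbitrary groups $G$ in positive characteristic, or for points of unbounded degree.

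Inequality \eqref{E:upper} is a form of the principle behind Nori's weak Lefschetz theorem \cite{Nori}: a divisor of positive self-intersection cannot lift to coverings of arbitrarily large degree. Its arithmetic counterpart is due to Bost \cite{Bost} and to Bost and Charles \cite{BC}. These results need positivity as an input. Proposition \ref{P:comb} manufactures it from many divisors whose lifts may all be very negative. The use of the Hodge index theorem to count points goes back to Mumford \cite{Mumford}. The alternative in Section \ref{S:field}, between a compact divisor of positive square and divisors which move, was used for leaves of foliations by Pereira and Spicer \cite{PS}.

\section{Varieties over a field}\label{S:field}
In this section $X$ is a smooth projective variety of dimension $n\ge2$ over an algebraically closed field $k$, and the tower is unramified over a dense open set $V$. We let $\cD$ be the set of all prime divisors of $X$ which are contained in $V$ and have finite decomposition group.

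\subsection{The intersection form}
Choose an ample divisor $H$ such that $T_X\otimes\cO_X(H)$ is globally generated. For a level $Y$, let $\pi:\overline Y\to X$ be the normalization of $X$ in $k(Y)$. The elements of $\mathrm{Div}_{\cD}(Y)$ are $\bb R$-Cartier on $\overline Y$, because their supports are complete and lie in the smooth open set $Y$. We abbreviate the intersection number $Z\cdot Z'\cdot(\pi^*H)^{n-2}$ to $Z\cdot Z'$.

\begin{lemma}\label{L:basic}
For every $A\in\cD$,
\[
 \sum_{D\in\cD,\ D\ne A}\frac{A\cdot D}{(H\cdot D)\,|G_D|}\le H\cdot A .
\]
\end{lemma}

\begin{proof}
We apply Proposition \ref{P:comb} with $c=1$ and $s(D)=H\cdot D$. Items (\ref{I:proj}) and (\ref{I:pos}) are standard. Item (\ref{I:hodge}) is the Hodge index theorem on $\overline Y$, since $(Z-\gamma Z)\cdot\pi^*H=0$. Item (\ref{I:count}) holds because the numbers $\tilde A\cdot E$ are non-negative integers with sum $n_A(A\cdot D)$.

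For item (\ref{I:adj}), note that $T_Y=\pi^*T_X$, and that the natural map $T_Y|_E\to\cO_E(E)$ is non-zero because $E$ is generically smooth. Hence $\cO_E(E+\pi^*H)$ has a non-zero section, and
\[
 E^2\ge-\pi^*H\cdot E=-n_D\,(H\cdot D). \qedhere
\]
\end{proof}

\subsection{Disjoint divisors}
We need the following theorem of Bogomolov, Pirutka and Silberstein \cite[Theorem 1.1]{BPS}, which extends results of Totaro \cite{Totaro} and Pereira \cite{Pereira}.

\begin{theorem}\label{T:BPS}
Given infinitely many pairwise disjoint prime divisors on a normal projective variety over an algebraically closed field, there is a surjective morphism to a smooth projective curve which contracts each of them to a point.
\end{theorem}

In positive characteristic the general fiber of such a morphism can be singular, so some care is needed in passing from one fiber to the others.

\begin{lemma}\label{L:fibration}
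Let $f:X\to B$ be a morphism onto a smooth projective curve with $f_*\cO_X=\cO_B$.
\begin{enumerate}
\item For all closed points $b$ of a dense open set $B^\circ\subset B$, the fiber $X_b$ is integral and its normalization map is a universal homeomorphism. If $n=2$, then $X_b$ has the same geometric genus as the geometric generic fiber.
\item If $f$ contracts infinitely many members of $\cD$, then $L=K'\cdot M$ with $K'/K$ finite and $M$ of transcendence degree one over $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The field $k(B)$ has transcendence degree one over the perfect field $k$ and is algebraically closed in $K$. Hence the generic fiber is geometrically integral \cite[Lemma 7.2]{Badescu}. It is regular, so it stays normal over the separable closure of $k(B)$. The further extension to the algebraic closure is purely inseparable. It follows that the normalization map of the geometric generic fiber is a universal homeomorphism. This map is defined over a finite extension of $k(B)$. Spreading it out over an open subset of the corresponding curve proves item (1).

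Under the hypothesis of item (2), infinitely many members of $\cD$ are fibers over $B^\circ$. The closed set $f(X-V)$ is then finite, and we remove it from $B^\circ$. Fix $b\in B^\circ$ with $X_b\in\cD$.

For a level $Y$, the restriction of $f\circ\pi$ over $B^\circ$ is proper and flat with geometrically reduced fibers. Its Stein factorization is therefore a connected \'etale covering $B_Y\to B^\circ$ \cite[X, 1.2]{SGA1}. Its degree $m_Y$ is the number of connected components of $\pi^{-1}(X_b)$. These components are irreducible, since by item (1) the scheme $\pi^{-1}(X_b)$ is homeomorphic to an \'etale covering of a normal variety. Thus $m_Y=|\Gamma|/n_{X_b}$.

Choose a level $Y'$ such that $G_{X_b}$ injects into its group. For every level $Y$ above $Y'$ we get
\[
 [k(B_Y):k(B_{Y'})]=[k(Y):k(Y')].
\]
The extension on the left is separable, and $k(B_{Y'})$ is algebraically closed in $k(Y')$. Hence $k(Y)=k(Y')\cdot k(B_Y)$. Take $K'=k(Y')$, and let $M$ be the union of the fields $k(B_Y)$.
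\end{proof}

\subsection{The alternative}

\begin{proposition}\label{P:field}
If $\sum_{D\in\cD}1/|G_D|=\infty$, then there is a morphism $f:X\to B$ onto a smooth projective curve, with $f_*\cO_X=\cO_B$, such that all but finitely many members of $\cD$ are fibers of $f$.
\end{proposition}

\begin{proof}
Let $N$ be the quotient of $NS(X)\otimes\bb R$ by the kernel of the intersection form. It is finite dimensional, and has signature $(1,\dim N-1)$ by the Hodge index theorem. Let $W\subset N$ be the span of $\cD$, and choose a basis $A_1,\dots,A_r$ of $W$ among the members of $\cD$.

Suppose that the form is non-degenerate on $W$. Then there are real numbers $a_i$ such that $H\cdot w=\sum a_i\,A_i\cdot w$ for all $w\in W$. Put $a=\max|a_i|$. For $D\in\cD$ distinct from the $A_i$ we have $H\cdot D\le a\sum A_i\cdot D$. Lemma \ref{L:basic} gives
\[
 \sum_{D\ne A_1,\dots,A_r}\frac1{|G_D|}\le a\sum_{i=1}^rH\cdot A_i ,
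\]
contrary to the hypothesis.

So $W$ is orthogonal to a non-zero isotropic vector, and is therefore negative semi-definite. The opposite of the form makes the quotient of $W$ by its radical a Euclidean space. Members of $\cD$ with negative square give non-zero vectors in this space with pairwise non-positive scalar products, so there are at most $2r$ of them.

The remaining members of $\cD$ lie in the radical. They are pairwise disjoint, because two distinct prime divisors which meet have positive product. Apply Theorem \ref{T:BPS} and take the Stein factorization. By Lemma \ref{L:fibration}, all but finitely many of the contracted divisors are whole fibers.
\end{proof}

\section{Arithmetic surfaces}\label{S:arith}
In this section $X$ is a regular integral scheme of dimension two, flat and projective over $\bb Z$, and the tower is unramified over a dense open set $V$. We let $\cD$ be the set of \emph{horizontal} prime divisors of $X$ which are contained in $V$ and have finite decomposition group. For a horizontal prime divisor $D$, we write $\deg D$ for the number of points of $D(\bb C)$.

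\begin{proposition}\label{P:arith}
The series $\sum_{D\in\cD}1/|G_D|$ converges.
\end{proposition}

We may assume that $\cD$ is not empty, and we fix $A\in\cD$. Let $k$ be the algebraic closure of $\bb Q$ in $K$, and let $G^{\geo}\subset G$ be the image of $\pi_1(V\otimes_{\cO_k}\bar k)$. The finite group $G_A$ has open image in $G/G^{\geo}$, so $G^{\geo}$ is infinite. In particular the components of $V(\bb C)$ are not simply connected. They correspond to the complex embeddings of $k$, so each of them contains a point of $A(\bb C)$.

We denote by $P$ the reduced horizontal part of $X-V$. Thus $V(\bb C)=X(\bb C)-P(\bb C)$.

\subsection{Arithmetic intersection numbers}
We first recall the facts we need. A Green function for a divisor $Z$ on a regular projective arithmetic surface is a function $g$ on the complex points, invariant under conjugation, such that $g+\log|f|$ is smooth for every local equation $f$ of $Z$. It defines a hermitian line bundle $\cO(Z,g)$ by $\|1_Z\|=e^{-g}$, with curvature form $\mu_g=\delta_Z+\frac i\pi\partial\bar\partial g$.

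The intersection product of such pairs is symmetric and bilinear. For a horizontal prime divisor $E$ it is given by
\begin{equation}\label{E:product}
 (Z,g)\cdot(E,g')=\adeg\cO(Z,g)|_E+\int g'\mu_g .
\end{equation}
If $Z$ is effective and does not contain $E$, then
\begin{equation}\label{E:height}
 \adeg\cO(Z,g)|_E=(Z\cdot E)_{\fin}+\sum_{y\in E(\bb C)}g(y),
\end{equation}
where $(Z\cdot E)_{\fin}$ is the logarithm of the order of the finite ring of functions on $Z\cap E$. This number is zero or at least $\log2$.

Heights attached to ample divisors are bounded below. That is, if a hermitian line bundle $\overline{\mathcal L}$ on $X$ has positive degree on the generic fiber, then there is a constant $C$ such that
\begin{equation}\label{E:ample}
 \adeg\overline{\mathcal L}|_D\ge-C\deg D
\end{equation}
for all horizontal prime divisors $D$.

Finally, we use the Hodge index theorem of Faltings \cite{Faltings} and Hriljac \cite{Hriljac}; see \cite{Moriwaki} or \cite{Bost} for arbitrary Green functions.

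\begin{theorem}\label{T:FH}
On a regular integral projective arithmetic surface, a real linear combination of pairs $(Z,g)$ which has degree zero on the generic fiber has non-positive self-intersection.
\end{theorem}

\subsection{Green functions with compact support}\label{SS:green}
Items (\ref{I:pos}) and (\ref{I:count}) of Proposition \ref{P:comb} call for Green functions which are non-negative, have non-negative curvature, and vanish beyond a distance independent of the level.

Give $V(\bb C)$ a complete conformal metric of constant curvature $0$ or $-1$, invariant under conjugation, and pull it back to every level. All components of all levels have the same universal covering, namely the Euclidean plane or the hyperbolic unit disc. Let $z$ be its standard coordinate.

Choose $0<r<r'$, with $r'<1$ in the case of the disc, and a smooth probability density $\nu$ with compact support in $(r,r')$. Set
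\[
 \varphi(z)=\int\max\left(0,\log\frac t{|z|}\right)\nu(t)\,dt .
\]
The function $\varphi$ is non-negative and vanishes for $|z|\ge r'$. For $|z|\le r$ it is positive and equals $-\log|z|+\kappa$, where $\kappa$ is a constant. The current $\delta_0+\frac i\pi\partial\bar\partial\varphi$ is the $\nu$-average of the uniform probability measures on the circles $|z|=t$, so it is a smooth non-negative form.

We regard $\varphi$ as a function of the distance to the origin, and let $R$ be the distance corresponding to $|z|=r'$. For a level $Y$ and $y,y'\in Y(\bb C)$, define
\[
 g(y,y')=\sum_\alpha\varphi(\operatorname{length}\alpha),
\]
where $\alpha$ runs over the geodesic segments from $y$ to $y'$. Equivalently, $g(y,\cdot)$ is the push-forward of $\varphi$ by a locally isometric universal covering map sending $0$ to $y$. Hence it has a logarithmic pole at $y$, is smooth elsewhere, and has non-negative curvature form. Both the function and its curvature form are supported in the closed ball of radius $R$ around $y$, which is compact.

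The kernel $g$ is symmetric, and invariant under $\Gamma$ and under conjugation. Unique lifting of geodesics gives
\begin{equation}\label{E:trace}
 \sum_{y'\in\pi^{-1}(x)}g(y,y')=g(\pi(y),x).
\end{equation}

For a prime divisor $E$ above a member of $\cD$, put $g_E=\sum_{y\in E(\bb C)}g(y,\cdot)$. By resolution of singularities \cite{Lipman}, $Y$ is open in a regular integral projective arithmetic surface $\overline Y$. The divisor $E$ is finite over $\bb Z$, hence closed in $\overline Y$, and $g_E$ extends by zero to a Green function for it. We define the form on $\mathrm{Div}_{\cD}(Y)$ by
\[
 E\cdot E'=(E,g_E)\cdot(E',g_{E'}).
\]

\begin{lemma}\label{L:first}
These forms satisfy items (\ref{I:proj}), (\ref{I:pos}) and (\ref{I:hodge}) of Proposition \ref{P:comb}.
\end{lemma}

\begin{proof}
Formula \eqref{E:product} only involves $Y$, so the form is $\Gamma$-invariant. By \eqref{E:trace} we have $\sum_{E|D}g_E=g_D\circ\pi$, and $\pi_*g_E=n_Dg_D$ for $E|D$. The projection formula follows from \eqref{E:product}. For distinct prime divisors, every term in \eqref{E:product} and \eqref{E:height} is non-negative. Item (\ref{I:hodge}) is Theorem \ref{T:FH}.
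\end{proof}

\subsection{Choice of the radius}
For $D\in\cD-\{A\}$, write $h_A(D)=\adeg\cO(A,g_A)|_D$. By \eqref{E:product} and \eqref{E:height},
\begin{equation}\label{E:chain}
 0\le(A\cdot D)_{\fin}\le h_A(D)\le A\cdot D .
\end{equation}

\begin{lemma}\label{L:radius}
For a suitable choice of $\varphi$ there is a constant $c_1$ such that $\deg D\le c_1h_A(D)$ for all $D\in\cD-\{A\}$.
\end{lemma}

\begin{proof}
Start with any choice $\varphi^0$, and let $h_A^0$ be the resulting height. Let $\lambda\ge0$ be a Green function for $P$, with $\lambda=0$ if $P$ is empty. Choose $m>0$ such that $mA-P$ has positive degree on the generic fiber. By \eqref{E:ample} there is $C>0$ such that
\[
 m\,h^0_A(D)\ge\sum_{x\in D(\bb C)}\lambda(x)-C\deg D .
\]
The set $\Omega=\{\lambda\le2C\}$ is a compact subset of $V(\bb C)$.

Now choose $\varphi$ with $r$ larger than the radii used for $\varphi^0$. Then $\varphi\ge\varphi^0$, so $h_A\ge h_A^0$. Every component of $V(\bb C)$ meets $A(\bb C)$, so we can take $r$ large enough that $g_A\ge\varepsilon$ on $\Omega$ for some $\varepsilon>0$.

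Let $d'$ be the number of points of $D(\bb C)$ in $\Omega$. Then $\varepsilon d'\le h_A(D)$, and
\[
 m\,h_A(D)\ge2C(\deg D-d')-C\deg D=C\deg D-2Cd' .
\]
We can take $c_1=m/C+2/\varepsilon$.
\end{proof}

We fix this choice of $\varphi$ from now on.

\subsection{Adjunction}

\begin{lemma}\label{L:adjunction}
There are a function $s:\cD\to\bb R_{>0}$ and a constant $c_2$ such that item (\ref{I:adj}) of Proposition \ref{P:comb} holds and $s(D)\le c_2\,(A\cdot D)$ for all $D\neq A$.
\end{lemma}

\begin{proof}
Let $\omega$ be the dualizing sheaf of $X$ over $\bb Z$, which is invertible. Choose a smooth hermitian metric on $\omega(P)$, invariant under conjugation. If $q$ is a local coordinate at a point of $P(\bb C)$, our complete metric is comparable near that point to $|dq|/|q|$ or to $|dq|/(|q|\log|q|^{-1})$. In either case the Riemannian norm of $dq/q$ is bounded below. So the chosen metric is bounded on $V(\bb C)$ by a constant times the Riemannian norm. After scaling it, we may assume that
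\begin{equation}\label{E:norm}
 \|dz\|(x)\le e^{\kappa}
\end{equation}
for every $x\in V(\bb C)$, where $z$ is the local coordinate at $x$ given by a locally isometric covering map sending $0$ to $x$. Put
\[
 h(D)=\adeg\omega(P)|_D,\qquad s(D)=\max(1,h(D)).
\]

Let $E|D$. Since $\pi$ is \'etale and $P$ does not meet $V$, the dualizing sheaf of $Y$ is $\pi^*(\omega(P))$. Adjunction gives
\[
 \bigl(\pi^*(\omega(P))\otimes\cO(E)\bigr)\big|_E\simeq\omega_{E/\bb Z}=\operatorname{Hom}_{\bb Z}(\cO_E,\bb Z).
\]
The trace is a non-zero regular section of this line bundle. At a point $y\in E(\bb C)$ it is the element of residue one, namely $dz\otimes(1_E/z)$. Near $y$ we have $g_E\ge\varphi=-\log|z|+\kappa$, so $1_E/z$ has norm at most $e^{-\kappa}$ at $y$. By \eqref{E:norm}, the trace has norm at most one at every complex point. The line bundle therefore has non-negative arithmetic degree. With \eqref{E:product} we obtain
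\[
 E^2\ge\adeg\cO(E,g_E)|_E\ge-n_Dh(D)\ge-n_Ds(D).
\]

For $m$ large, \eqref{E:ample} applies to $\cO(A,g_A)^{\otimes m}\otimes\omega(P)^{-1}$ and gives $h(D)\le m\,h_A(D)+C\deg D$. Since $1\le\deg D$, the bound on $s(D)$ follows from Lemma \ref{L:radius} and \eqref{E:chain}.
\end{proof}

\subsection{Proof of Proposition \ref{P:arith}}
It remains to check item (\ref{I:count}). There is a bound $M$, independent of $x\in V(\bb C)$, for the number of geodesic segments of length at most $2R$ from a given point $a\in A(\bb C)$ to $x$. Indeed, these segments correspond to the lifts of $a$ lying in a ball of radius $2R$ in the universal covering, and distinct lifts are separated by at least twice the injectivity radius at $a$.

Let $\tilde A|A$, let $D\ne A$, and suppose that $E|D$ satisfies $\tilde A\cdot E\ne0$. By \eqref{E:product} and \eqref{E:height}, either $E$ meets $\tilde A$, or some point of $E(\bb C)$ is within distance $2R$ of $\tilde A(\bb C)$.

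The number of divisors of the first kind is at most
\[
 \frac{(\tilde A\cdot\pi^*D)_{\fin}}{\log2}=\frac{n_A\,(A\cdot D)_{\fin}}{\log2}.
\]
The set $\tilde A(\bb C)$ has $n_A\deg A$ points, and each of them is within distance $2R$ of at most $M\deg D$ points above $D(\bb C)$. So there are at most $n_AM\deg A\deg D$ divisors of the second kind. By Lemma \ref{L:radius} and \eqref{E:chain}, item (\ref{I:count}) holds with
\[
 c=\frac1{\log2}+c_1M\deg A .
\]
Proposition \ref{P:comb} and Lemma \ref{L:adjunction} now give
\[
 \sum_{D\in\cD,\ D\ne A}\frac1{|G_D|}\le c\,c_2\,s(A),
\]
which proves the proposition. \qed

\section{Proofs of Theorems \ref{THM:arith}, \ref{THM:geom} and \ref{THM:rational}}\label{S:proofs}

\subsection{Removing tame ramification}
The following lemma reduces tame towers over surfaces to the situation of Sections \ref{S:field} and \ref{S:arith}. The last step of its proof is standard; see for instance \cite[Section 6]{Chenal}.

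\begin{lemma}\label{L:tame}
Let $X$ be as in Theorem \ref{THM:arith} or Theorem \ref{THM:geom}, with $\dim X=2$. Let $L/K$ be a tame tower, unramified outside the strict normal crossing divisor $\Delta$. Then there are a finite subextension $K'/K$, a regular projective model $X'$ of $K'$, and a dense open set $V\subset X'$ such that
\begin{enumerate}
\item the tower $L/K'$ is unramified over $V$; and
\item every prime divisor $D\not\subset\Delta$ with $G_D$ finite lies below a prime divisor of $X'$ contained in $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a closed point $x\in\Delta$, let $I_x\subset G$ be the image of the fundamental group of the complement of $\Delta$ in the strict henselization at $x$. By Abhyankar's lemma \cite[XIII, 5.2--5.3]{SGA1}, the tower is locally contained in the extension generated by the roots of the equations of the branches of $\Delta$, of orders prime to the residue characteristic. Thus $I_x$ is abelian. It is topologically generated by one inertia generator $\tau$ at a smooth point of $\Delta$, and by two inertia generators $\tau_1,\tau_2$ at a crossing. We normalize these generators by a single choice of roots of unity.

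Let $D\not\subset\Delta$ have finite decomposition group, and consider a branch of $D$ through $x$. If $x$ is a smooth point of $\Delta$ and the order of contact is $a$, then the inertia group of the branch has image generated by $\tau^a$. This image lies in a conjugate of $G_D$, so $I_x$ is finite. If $x$ is a crossing and the orders of contact are $a,b>0$, then in the same way $\tau_1^a\tau_2^b$ has finite order.

Suppose that $x$ is a crossing with $I_x$ infinite. The group
\[
 \Lambda_x=\{(a,b)\in\bb Z^2:\ \tau_1^a\tau_2^b\text{ has finite order}\}
\]
then has rank at most one. Blowing up $x$ preserves tameness, and replaces the pair $(\tau_1,\tau_2)$ by the pairs $(\tau_1,\tau_1\tau_2)$ and $(\tau_1\tau_2,\tau_2)$. This amounts to subdividing the positive quadrant along the diagonal. If $\Lambda_x$ meets the open quadrant, the Euclidean algorithm gives finitely many such blow-ups after which its ray is an edge of the subdivision. Then $\Lambda_x$ meets the interior of none of the cones, so the strict transform of $D$ passes through none of the new crossings.

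These blow-ups do not depend on $D$. After performing them, every $D$ as above meets $\Delta$ only at points with $I_x$ finite. In other words, $D$ lies in the complement $X^\circ$ of the components of $\Delta$ with infinite inertia.

The groups $I_x$ with $x\in X^\circ\cap\Delta$ are finite and fall into finitely many conjugacy classes. Choose an open normal subgroup $G'\subset G$ meeting them trivially, and let $K'$ be its fixed field. Let $K''\subset L$ be a finite Galois extension of $K$ containing $K'$. Over the strict henselization at such a point $x$, the normalizations of $X^\circ$ in $K'$ and in $K''$ are disjoint unions of copies of the same local covering with group $I_x$. So the second normalization is \'etale over the first. It suffices to let $X'$ be a resolution of the normalization of $X$ in $K'$, and $V$ the preimage of $X^\circ$.
\end{proof}

Distinct divisors of $X$ lie below distinct divisors of $X'$, and decomposition groups can only shrink in passing from $K$ to $K'$. Hence, if $\sigma(X,L)=\infty$, the series for $L/K'$ taken over the prime divisors contained in $V$ also diverges.

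\subsection{Proof of Theorem \ref{THM:geom}}
Suppose that $\sigma(X,L)=\infty$. In the unramified case take $V=X$. In the tame case replace $X$ by the model given by Lemma \ref{L:tame}. Proposition \ref{P:field} and item (2) of Lemma \ref{L:fibration} give the conclusion. \qed

\subsection{Proof of Theorem \ref{THM:rational}}
Consider the tower with group $\pi_1(X)$. Every rational curve splits completely, because its normalization is simply connected. If there are infinitely many, Proposition \ref{P:field} shows that infinitely many of them are fibers of one fibration. By item (1) of Lemma \ref{L:fibration}, the geometric generic fiber is a rational curve. Hence $X$ is uniruled. \qed

\subsection{Proof of Theorem \ref{THM:arith}}
Assume that $G^{\geo}=\operatorname{Gal}(L/K\cdot k_L)$ is infinite. This assumption is preserved when $K$ is replaced by a finite subextension of $L$. By Lemma \ref{L:tame}, we may suppose that the tower is unramified over an open set $V$, with $V=X$ if $\dim X\ge3$. It is enough to sum over the prime divisors contained in $V$. Let $k$ be the algebraic closure of $\bb Q$ in $K$.

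We begin with the vertical divisors. All but finitely many of them are smooth, geometrically connected fibers $X_{\mathfrak p}$ over primes of $\cO_k$. If such a fiber lies in $V$ then, by properness, so does the restriction of $X$ to the local ring at $\mathfrak p$. Let $\cO$ be the completed strict henselization of that ring. The geometric special fiber of $X_{\cO}$ has the same fundamental group as $X_{\cO}$ \cite[X, 2.1]{SGA1}, and the geometric generic fiber maps to $X_{\cO}$. Thus $G_{X_{\mathfrak p}}$ contains $G^{\geo}$. So only finitely many vertical divisors contribute to the series.

If $\dim X=2$, the horizontal divisors are handled by Proposition \ref{P:arith}.

Let $\dim X\ge3$, and let $\cD$ be the set of horizontal prime divisors with finite decomposition group. Suppose that $\sum_{D\in\cD}1/|G_D|=\infty$. For $D\in\cD$, each component of $D_{\bar k}$ has decomposition group in $G^{\geo}$ of order at most $|G_D|$. We can therefore apply Proposition \ref{P:field} to $X_{\bar k}$ and the tower with group $G^{\geo}$. By generic smoothness, after removing finitely many members from $\cD$, each $D_{\bar k}$ is a union of smooth fibers of one morphism to a curve. The varieties $D_k$ are then smooth and pairwise disjoint.

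Choose a smooth curve $C\subset X_k$ which is a general complete intersection of very ample divisors. By the Lefschetz theorem, $\pi_1(C_{\bar k})$ surjects onto $G^{\geo}$. Resolving the closure of $C$ gives a regular projective arithmetic surface $S$ with a morphism to $X$. The image of $\pi_1(S)$ in $G$ is infinite, so it defines an unramified tower over $S$.

For each $D\in\cD$ pick a closed point $x_D\in C\cap D_k$. These points are distinct. Since $D_k$ is normal, $G_D$ is the image of $\pi_1(D_k)$, so it contains a conjugate of the decomposition group of $x_D$. The series over the horizontal divisors of $S$ therefore diverges. This contradicts Proposition \ref{P:arith}. \qed

\subsection{Remarks on the hypotheses}
Tameness cannot be dropped from Theorem \ref{THM:geom}. Enumerate the irreducible curves $D_1,D_2,\dots$ of the affine plane over $\overline{\bb F}_p$. Choose polynomials $f_1,f_2,\dots$ of distinct degrees prime to $p$, with $f_m$ vanishing on $D_i$ for all $i\le p^{2m}$. The equations $z_m^p-z_m=f_m$ define an infinite tower, unramified over the affine plane, in which $|G_{D_i}|\le p^{m-1}$ for $i\le p^{2m}$. So the series diverges. Yet the tower is not of the form $K'\cdot M$. In a tower of that form the curves on which the functions of $M$ are not all constant have infinite decomposition group, while here every $G_{D_i}$ is finite.

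I do not know whether tameness is needed in Theorem \ref{THM:arith}. The argument also leaves open whether infinitely many divisors can have finite decomposition groups, necessarily of unbounded order, when the series converges in Theorem \ref{THM:arith} or Theorem \ref{THM:geom}. Finally, it bounds the number of completely split divisors but not their degrees or heights.

\end{document}
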